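\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[round]{natbib}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{Def}{Definition}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\psum}{\sideset{}{'}\sum}

\title[Slices and reflection positivity]{Slices and reflection positivity:
  application to distances in triangulations with matter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study distances in random planar triangulations coupled to an arbitrary
spin system with finitely many states and positive, symmetric,
nearest-neighbour weights. We prove that with $n$ faces the diameter is at
least $n^c$ with high probability, where $c>0$ depends neither on the system
nor on the temperature. Thus no such model has a crumpled phase. The proof
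combines the slice decomposition with reflection across geodesics. As an
application, we show that the mass of the distance-dependent two-point
function always vanishes at the critical point.
\end{abstract}
\maketitle

\section{Introduction}

Distances in planar maps are well understood when the maps carry no matter.
Cutting a map along geodesics produces \emph{slices}, from which
\cite{BG} computed the generating function of maps with two points at a given
distance. \cite{AB12} carried this decomposition over to constellations, and
\cite{AB25} to all hypermaps, with the Ising model as a main motivation. In
uniform maps of size $n$, distances are of order $n^{1/4}$ \citep{CS}.

Much less is known once the map is weighted by the partition function of a spin
system. The available results concern exactly solvable models. Growth exponents
were obtained by \cite{GHS} for several models encoded by walks, and a metric
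scaling limit for critical Fortuin--Kasteleyn maps is announced in \cite{OAI}.
For Ising triangulations, \cite{AMS} constructed the local limit and left its
volume growth open. For several copies of the Ising or Potts model, whose
central charge may exceed $1$, one relies on simulations and heuristics
\citep{ADJT,David}.

Two basic questions make sense for every spin system. The first is whether
matter can \emph{crumple} the surface, that is, make its diameter smaller than
every power of its size. The second concerns the exponential decay rate, or
\emph{mass}, of the two-point function. It exists by subadditivity \citep{AW},
and a continuum limit requires that it vanish at the critical point. As noted by
\citet[Section~2.3]{AJW}, the general arguments do not show that it does.

In this paper we answer both questions for all spin systems with finitely many
states and positive weights. With spins, slices remember their whole boundary,
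and we do not try to count them. We bound their norms instead, by gluing them to
their mirror images, in the spirit of the chessboard estimates of \cite{FILS}.
The difficulty is that the surface is random, so that the mirror can be located
in many ways after the gluing. The next section states the results and describes
the plan of the proof.

\section{Definitions and main results}

A \emph{triangulation} is a planar map whose faces all have degree $3$, loops
and multiple edges being allowed. Its number $n$ of faces is even, and it has
$3n/2$ edges and $n/2+2$ vertices. It is \emph{rooted} if a corner is marked.

\begin{Def}
A \emph{spin system} consists of a finite set $S$, a function
$\mu:S\to(0,\infty)$, and a positive function $W$ of six spins placed on the
vertices and sides of a triangle, invariant under the six symmetries of the
triangle. A \emph{spin triangulation} $M$ has an element of $S$ on each vertex
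and each edge. Its weight is
$\omega(M)=\prod_{\mathrm{vertices}}\mu\,\prod_{\mathrm{faces}}W$.
\end{Def}

This covers spins on the vertices with any positive symmetric interaction along
the edges, in any external field. It covers ferromagnetic Ising and Potts spins
on the faces: write the interaction matrix as the square of a symmetric matrix
with positive entries, and sum over the spin of each face. It also covers any
finite number of such models living on the same triangulation.

Let $Z_n$ be the total weight of rooted spin triangulations with $n$ faces, and
$Z_n(r)$ the contribution of those of graph diameter at most $r$. The limit
$g_c^{-1}=\lim Z_n^{1/n}$ exists along even $n$, see
Section~\ref{sec:gluing}. Our main result is the following.

\begin{thm}\label{thm:diam}
There is an absolute constant $c>0$ such that, for every spin system and all
large even $n$,
\[ Z_n(n^c)/Z_n\le \exp(-n^{3/4}). \]
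\end{thm}

We deduce it from a bound on the entropy lost by confining the surface.

\begin{thm}\label{thm:conf}
There is an absolute constant $K$ such that, for every spin system, all large
integers $r$ and all $n\le 2^r$,
\[ Z_n(r)\,g_c^{\,n}\le \exp\bigl(r^K-n/r^K\bigr). \]
\end{thm}

The \emph{two-point function} $G_d(g)$ is the sum of $g^n\omega(M)$ over spin
triangulations with two ordered marked corners at graph distance $d$. Its mass
is $m(g)=-\lim_d d^{-1}\log G_d(g)$, for $g\le g_c$. In Section~\ref{sec:mass}
we prove:

\begin{thm}\label{thm:mass}
There is an absolute constant $\nu>0$ such that, for every spin system,
$m(g)\le(g_c-g)^\nu$ for all $g\le g_c$ close enough to $g_c$. In particular
$m(g_c)=0$.
\end{thm}

No assumption is made on the asymptotics of $Z_n$. The exponents given by the
proof are very small, and we do not identify the true ones. Note also that
Theorem~\ref{thm:diam} concerns the diameter, and not the distance between two
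typical vertices.

Section~\ref{sec:gluing} collects elementary bounds. In
Section~\ref{sec:lengths} we make geodesics unique by giving random lengths to
the edges, and bound the number of possible locations of a mirror.
Section~\ref{sec:slices} introduces slices and their norms, and
Section~\ref{sec:conf} contains the proofs of Theorems~\ref{thm:diam}
and~\ref{thm:conf}.

Throughout, $g\in[g_c/2,g_c]$, and $C$ denotes constants depending only on the
spin system. The integer $r$ is large in terms of the spin system. The letter
$P$ denotes a power of $r$ with an absolute exponent, which may change from one
occurrence to the next.

\section{Gluing inequalities}\label{sec:gluing}

Parts (a) and (b) below follow the classical argument of \cite{AW}.

\begin{prop}\label{prop:basic}
The limits defining $g_c\in(0,\infty)$ and $m(g)\ge0$ exist, and:
\begin{itemize}
\item[(a)] $Z_ng_c^n\le C$;
\item[(b)] $G_d(g)\le Ce^{-m(g)d}$;
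\item[(c)] $Z_ng_c^n\ge\exp(-Cn^{2/3}\log n)$.
\end{itemize}
\end{prop}

\begin{proof}
Given a corner at a vertex $v$, double the edge following it and draw a loop at
$v$ inside the resulting digon. This creates one triangle and a hole bounded by
the loop. Do so in two triangulations, at $v$ and $v'$, and join the two loops by
a cylinder made of two triangles and two edges $vv'$. Give the new edges a fixed
spin. We have added four faces, and every path from one triangulation to the
other goes through $v$ and $v'$.

Put $\kappa(g)=(g\min W)^4$ and $Y_n=\kappa(g_c)Z_ng_c^n$. Rooting in the
cylinder, we get $Y_{n+n'+4}\ge Y_nY_{n'}$. The same inequality holds with any
number in place of $g_c$, and $Z_n\le C^n$. Fekete's lemma gives the existence
of $g_c$ and $Y_n\le1$, which is (a).

Next, glue the second marked corner of one triangulation to the first marked
corner of another. If the two distances $d,d'$ are known, we recover $v$ and
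$v'$ on any geodesic between the remaining marks. Hence
$G_{d+d'+1}\ge\kappa G_dG_{d'}$. For $g<g_c$ the sum $\sum_dG_d$ is finite,
which forces $\kappa G_d\le1$. This extends to $g_c$ by monotone convergence, and
(b) follows from Fekete's lemma.

For (c) we use the theorem of \cite{LT}: a planar graph with $N$ vertices has a
set of at most $\sqrt{8N}$ vertices whose removal leaves components of size at
most $2N/3$. Apply it to the dual of a triangulation with $N$ faces, and cut
along all sides of the selected faces. Fill each hole of each piece with a cone,
giving the new vertices and edges a fixed spin. For large $N$ we get
$O(\sqrt N)$ triangulations, of sizes $n_i\le3N/4$ with
$N\le\sum n_i\le N+C\sqrt N$. There are at most $N^{C\sqrt N}$ ways to choose
the sizes, the cones, the matching of the cut edges and the root. Thus
$Y_N\le N^{C\sqrt N}\max\prod_iY_{n_i}$.

The function $f(N)=\max_{k\le N}k^{-1}\log Y_k$ is nonpositive and tends to $0$.
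We have shown that $f(N)\le f(3N/4)+CN^{-1/2}\log N$. Summing over the scales
$(4/3)^jN$ gives $f(N)\ge-CN^{-1/2}\log N$. Let $k$ realize the maximum for
$N=n^{2/3}$, and write $n=j(k+4)+k'$ with $2\le k'<k+6$. Then
$Y_n\ge Y_k^jY_{k'}$ and $Y_{k'}\ge e^{-Ck'}$, which gives (c).
\end{proof}

We write $\sum'$ for a sum over unrooted objects, each divided by its number of
automorphisms. By (b),
\begin{equation}\label{eq:two}
\psum_{\text{graph diameter}\le D}n^2g^n\omega(M)\le CD\qquad(D\ge1).
\end{equation}
We also set $\zeta(N)=\sup_{n\ge N}Z_ng^n$, which is bounded by (a).

\section{Random lengths and geodesics}\label{sec:lengths}

Let $L=2^{r^2}$. We give the edges independent integer lengths $\lambda\ge L$,
with law $\pi(\lambda)=L^{-1}(1-1/L)^{\lambda-L}$. From now on geodesics refer to
these lengths, and $d_x$ is the distance to the vertex $x$. If the metric
diameter is at most $DL$, then the graph diameter is at most $D$.

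A \emph{decorated} map carries spins and lengths. It may have boundaries, or be
just a path or a cycle. If it has $n$ triangular inner faces, its weight is
\[ \wt=g^n\prod_{\text{inner faces}}W\prod_{\text{vertices}}\mu
\prod_{\text{edges}}\pi(\lambda). \]

\begin{Def}
Let $\phi$ be a function from the vertices to $\frac12\mathbb Z$. The
\emph{slack} of an edge $ab$ is $\lambda(ab)-|\phi(a)-\phi(b)|$, and the edge is
\emph{tight} if its slack is $0$. We call $\phi$ a \emph{height function} if all
slacks are nonnegative and at most one tight edge goes down from each vertex.
A vertex from which none goes down is a \emph{source}.
\end{Def}

A \emph{descending path} follows tight edges downwards. It is the only geodesic
between its ends. A height function is determined by its sources and their
heights.

On a triangulation with one source, the tight edges form a spanning tree. The
other edges are dual to a spanning tree of the faces, the \emph{dual tree}. Each
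non-tight edge forms a simple cycle with the descending paths from its ends,
stopped when they meet; we call it the \emph{cycle} of the edge. With two sources,
the tight edges form two trees. The edges joining these trees are dual to a
cycle, and form the \emph{interface}.

The lengths are \emph{generic} if all geodesics are unique. Each $d_x$ is then a
height function. A vertex is a \emph{star} for $(x_1,x_2,x_3)$ if it is joined to
$x_1,x_2,x_3$ by three pairwise edge-disjoint geodesics.

\begin{lem}\label{lem:random}
Fix a triangulation with $n\le L$ faces, and let $D\ge1$.
\begin{itemize}
\item[(a)] The lengths are generic with probability at least $1-Cn^2/L$.
\item[(b)] For fixed $x_1,x_2,x_3$, the expected number of stars, counted on the
event that the metric diameter is at most $DL$, is at most $CD^2n^{2/3}$.
\item[(c)] Fix a vertex $x$. The probability that $d_x$ is a height function for
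which more than $3\sqrt n$ edges have slack in $(0,L/\sqrt n\,]$ is at most
$e^{-\sqrt n}$.
\end{itemize}
\end{lem}

\begin{proof}
We use the isolation argument of \cite{MVV}. Let $1/L\le\eta\le1$. Call $v\ne x$
\emph{ambiguous} for $x$ if two distinct edges $vv'$ satisfy
$\lambda(vv')+d_x(v')<d_x(v)+\eta L$. We may take one of them, $e=vv'$, to start
a geodesic to $x$. The path through the other one does not return to $v$, since
all lengths are at least $L$. Hence $\lambda(e)\in(\theta-\eta L,\theta]$, where
$\theta$ is the value of $d_x(v)-d_x(v')$ in the graph without $e$. Given the
other lengths, this has probability at most $2\eta$. The expected number of
ambiguous vertices is therefore at most $6\eta n$. Taking $\eta=1/L$ gives (a).

For (b), write $d_i=d_{x_i}$. Let $v\notin\{x_1,x_2,x_3\}$ be a star which is
ambiguous for none of the $x_i$. For $j\ne i$, the function $d_j-d_i$ increases
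by at least $\eta L$ along the first edge of the geodesic from $v$ to $x_i$, and
does not decrease afterwards.

Suppose that $(d_1-d_3,d_2-d_3)$ lies in the same square of side $\eta L/5$ at
three such stars $v,v',v''$. Let $U_i$ be the union of their geodesics to $x_i$,
each deprived of its first vertex. On $U_i$, the function $d_j-d_i$ exceeds its
value at $v$ by more than $\eta L/2$. Thus $U_1,U_2,U_3$ are disjoint and avoid
$v,v',v''$. They are also connected and adjacent to these three vertices. This
gives a $K_{3,3}$ minor, which is impossible. So there are at most $CD^2/\eta^2$
such stars, and we take $\eta=n^{-1/3}$.

For (c), condition on $d_x$ being a height function, with given tight edges of
given lengths. The other lengths are independent, each conditioned to have
positive slack. Every value then has probability at most $1/L$. There are $n-1$
non-tight edges, so the number $X$ to be bounded satisfies
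$\mathbb Ee^X\le\exp((e-1)\sqrt n)$.
\end{proof}

A decorated triangulation with $n$ faces is \emph{$\Lambda$-regular} if:
\begin{itemize}
\item[(i)] its lengths are generic;
\item[(ii)] for each $d_x$, at most $3\sqrt n$ edges have slack in
$(0,L/\sqrt n\,]$;
\item[(iii)] for each height function with one source, every path in the dual
tree has at most $\Lambda$ edges, and for each height function with two sources,
the interface has at most $\Lambda$ edges.
\end{itemize}

\begin{lem}\label{lem:mirrors}
Let $x,y$ be two faces of a $\Lambda$-regular triangulation of metric diameter at
most $DL$. There are at most $CD^2\Lambda^3\sqrt n$ pairs $(\rho,e)$ such that
$e$ is non-tight for $d_\rho$ and its cycle passes through $\rho$ and separates
$x$ from $y$.
\end{lem}

\begin{proof}
Fix two vertices $p,q$ and put $f=d_q-d_p$. For $s\in\mathbb Z+\frac12$ with
$|s|<d_p(q)$, the function $\min(d_q,d_p+s)$ is a height function with sources
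$p,q$. Its interface consists of the edges across which $f-s$ changes sign.
Summing over $s$,
\[ \sum_{\text{edges }ab}|f(a)-f(b)|\le2DL\Lambda . \]
Suppose that the geodesics from $v\notin\{p,q\}$ to $p$ and to $q$ start with
different edges, and let $vv'$ be the first edge towards $p$. Then
$f(v')-f(v)=\lambda(vv')+d_q(v')-d_q(v)$. This equals $2\lambda(vv')$ if $vv'$
is tight for $d_q$, and is at least its slack otherwise. By (ii), there are at
most $(3+2D\Lambda)\sqrt n$ such vertices $v$.

Now take $(\rho,e)$ as in the statement. The cycle consists of $e$ and two
edge-disjoint geodesics $\sigma,\sigma'$ issued from $\rho$. It meets a fixed
geodesic from a vertex of $x$ to a vertex of $y$, at some vertex $p$, say
$p\in\sigma$. There are at most $D+1$ possibilities for $p$. The path from $x$ to
$y$ in the dual tree of $d_p$ crosses the cycle. All edges of $\sigma$ are tight
for $d_p$, so the crossed edge has an end $q$ on $\sigma'$. There are at most
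$2\Lambda$ possibilities for $q$. Either $\rho\in\{p,q\}$, or $\rho$ is one of the
vertices $v$ counted above. Finally, given $\rho$, the edge $e$ is crossed by the
path from $x$ to $y$ in the dual tree of $d_\rho$, which leaves at most $\Lambda$
possibilities.
\end{proof}

\section{Slices, rings, and strips}\label{sec:slices}

All pieces considered in this section have edge lengths at most $r^3L$. A
decorated path or cycle $w$ with at most $p$ edges then satisfies
$e^{-pP}\le\wt(w)\le e^{pP}$, for $p\ge1$.

\begin{Def}
A \emph{slice} is a decorated triangulation of a polygon, with a height function
defined up to an additive constant and having a single source, the \emph{apex}.
Its boundary is simple, and consists of a non-tight edge, the \emph{base}, and of
the descending paths from the ends of the base to the apex, the two \emph{sides}.
A side may have no edge. The \emph{shape} of the slice is the pair of the numbers
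of edges of its left and right sides.
\end{Def}

In a triangulation or slice with one source, a region bounded by the cycle of a
non-tight edge is a slice, provided the source is not in its interior. Indeed,
a descending path started in the region reaches the cycle and then follows it.
In particular, if $abc$ is the face incident to the base $ab$ of a slice, then
each of $ac$ and $cb$ is either tight or the base of a smaller slice. We call
such a smaller slice a \emph{child}.

The \emph{boundary word} $w$ of a slice is its decorated boundary, with the base
and the apex marked. To a family of slices we associate a vector and a norm:
\[ A(w)=\sum_{\text{slices with boundary }w}
\frac{\wt(\text{slice})}{\sqrt{\wt(w)}},\qquad
\|A\|=\sum_{\text{shapes}}\Bigl(\sum_{w\text{ of this shape}}A(w)^2\Bigr)^{1/2}.
\]
Reflection preserves weights. Gluing a slice to the mirror image of another with
the same boundary word gives a triangulation with one source. Hence
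\begin{equation}\label{eq:double}
\sum_wA(w)^2\le2\psum_M\wt(M)\,\#\{(\rho,e)\},
\end{equation}
where we count the pairs such that $d_\rho$ is a height function and the cycle of
$e$ passes through $\rho$ and cuts $M$ into a slice of the family and the mirror
image of one.

\begin{lem}\label{lem:bilinear}
Let $A',A''$ be the vectors of two families. The vector $Q(A',A'')$ of the slices
having a left child in the first family and a right child in the second is
bilinear, and $\|Q(A',A'')\|\le C\|A'\|\,\|A''\|$.
\end{lem}

\begin{proof}
We may fix the shapes of the two children. They are glued along the shorter of
their two sides issued from $c$. Call this path $z$, and let $o$ be its lower
end. The boundaries of the children and of the parent are $(ac,x,z)$, $(cb,z,y)$
and $(ab,x,y)$, where $x$ and $y$ are paths from $a$ and $b$ to $o$. The numbers
of edges of $x,y,z$ and the shape of the parent are determined. The contribution
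of the parent to $Q$ is the product of the contributions of the children to $A'$
and $A''$, times
\[ gW\mu(o)^{-1/2}\sqrt{\pi(ab)\pi(ac)\pi(cb)} . \]
Sum $\sqrt{\pi(ac)}A'$ over the spin and length of $ac$. By Cauchy--Schwarz we
get a matrix $F'(x,z)$ of Hilbert--Schmidt norm at most $C\|A'\|$. Define
$F''(z,y)$ likewise. Then $Q\le C\sqrt{\pi(ab)}\,(F'F'')(x,y)$, and the
Hilbert--Schmidt norm is submultiplicative.
\end{proof}

A \emph{ring} with $t\ge0$ steps is a slice from which we remove the interior of
a descendant of generation $t$. The other children met on the way are its
\emph{lateral slices}. The outer and inner boundary words $w,w'$ may share
vertices and edges. The \emph{kernel} of a family of rings is
\[ H(w,w')=\sum\frac{\wt(\text{ring})}{\sqrt{\wt(w)\wt(w')}}. \]
Nesting rings multiplies their kernels, and filling them with slices gives the
vector $HA$. We write $\|H\|$ for the operator norm associated with $\|\cdot\|$,
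and $\|H\|_2$ for the Euclidean operator norm. In a ring with $V$ faces, at most
$3V$ edges lie on only one of the two boundaries. So each inner shape allows at
most $(6V+1)^2$ outer shapes.

\begin{lem}\label{lem:ring}
Consider rings with exactly $V$ faces and at most $p$ edges on the inner
boundary. For every $k\ge1$, their kernel satisfies
\[ \|H\|\le(6V+1)^2\Bigl[e^{pP}\bigl(Ck(V+p)\bigr)^{4k+4}\zeta(2kV)
\Bigr]^{1/(2k)}. \]
In particular, taking $k=pP$, we have $\|H\|\le P(V+p)^8$.
\end{lem}

\begin{proof}
Fix both shapes and use $\|H\|_2^{2k}\le\operatorname{Tr}(H^TH)^k$. A term of the
trace is a chain of $2k$ rings, alternately reflected, which begins and ends with
the same inner boundary word $w$. It contributes $\wt(\text{chain})/\wt(w)$.
Closing both ends with cones gives a triangulation with between $2kV$ and
$2kV+2p$ faces and two marked vertices, and changes the spin weight by a factor
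between $C^{-p}$ and $C^p$. It is thus enough to show that each of the $2k+1$
boundary cycles in the chain is determined by its oriented base and its apex.

Shift the heights of the rings so that they agree along the gluing cycles. All
slacks in the chain are then nonnegative, so the sides are geodesics of the
chain. Another geodesic with the same ends as a side would also descend along
tight edges. The two paths would separate at some vertex $z$, through edges
belonging to two different rings, and meet again lower down.

The vertex $z$ lies on all the cycles between these two rings. It is the apex of
one of them, for otherwise consecutive rings would have the same descending edge
at $z$. The two paths leave $z$ on opposite sides of this cycle. They cannot
return to it, as $z$ is its lowest point, and so they cannot meet again. Each
side is therefore the only geodesic between its ends.
\end{proof}

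A triangulation with one source $\rho$ can be \emph{opened} into a slice as
follows. Take a tight edge at $\rho$, of length $\lambda$, and add a parallel edge
of length $\lambda+1$. Inside the digon draw a loop of length $L$ at $\rho$, and
take it as the whole boundary. The new edges get a fixed spin. This adds one face
and divides the weight by at most $e^P$.

\begin{lem}\label{lem:criterion}
Consider a class of slices closed under taking children, an integer $\ell\ge1$
and $0<h\le1/\ell$. Let $\alpha$ be the norm of the vector of the slices of the
class with a number of faces in $[\ell,2\ell)$. Let $H$ be the kernel of the rings
of the class whose lateral slices all have fewer than $\ell$ faces, counted with
an extra weight $e^h$ per face, and let $\gamma\ge\max(1,\|H\|)$.

If $\gamma^2\alpha\le1/C$ for a suitable $C$, then for $\ell\le n\le2^r$ the
rooted decorated triangulations with $n$ faces having an opening in the class
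have total weight at most $e^{P-hn}$.
\end{lem}

\begin{proof}
Let $\beta_k$ be the norm of the vector of the slices of the class with between
$\ell$ and $k$ faces, with an extra weight $e^h$ per face. Starting from such a
slice, move to its child with at least $\ell$ faces as long as there is exactly
one. We stop at a slice which either has fewer than $2\ell$ faces, or has two
children with at least $\ell$ faces. By Lemma~\ref{lem:bilinear},
\[ \beta_k\le\gamma\bigl(e^2\alpha+C\beta_{k-1}^2\bigr). \]
By induction $\beta_k\le2e^2\gamma\alpha\le1$ for all $k$. Openings have at most
$|S|^2$ possible boundary words, and each comes from at most $3n$ rooted
triangulations.
\end{proof}

We finally describe a transfer matrix. A \emph{gate} is a decorated path with a
height function, made of a non-tight edge and of two descending paths issued from
its ends, the first and second \emph{arms}. An \emph{elementary strip} consists
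of:
\begin{itemize}
\item a triangle $abc$ in which $ab$ and $cb$ are non-tight;
\item a descending path from $b$, labelled as the first or the second arm;
\item if $ac$ is non-tight, a slice with base $ac$ and a descending path from its
apex; if $ac$ is tight, a descending path from its lower end.
\end{itemize}
Its entrance and exit are the gates containing $ab$ and $cb$. A \emph{strip} with
$t$ steps is a sequence of $t$ elementary strips, each exit being glued to the
next entrance. A strip from $w$ to $w'$ contributes
$\wt(\text{strip})/\sqrt{\wt(w)\wt(w')}$ to the entry $(w,w')$ of a matrix, and
this is multiplicative. Reflection exchanges the entrance and the exit. The edges
of the $i$-th arm which are common to the entrance and the exit form a final part
of this arm, the $i$-th \emph{tail}.

We use strips in two ways.
\begin{itemize}
\item[(S1)] Take a strip with empty tails whose entrance and exit are equal, and
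glue them. We get a triangulation with two sources $u,v$, an interface of $t$
edges, and one marked interface edge. This is a bijection, and the strip
contributes $\wt(M)/(\mu(u)\mu(v))$. For the inverse, cut along the interface
edges and the descending paths from their ends. Each face crossed by the
interface has a third side $ac$. Either $ac$ is tight, or the cuts from $a$ and
$c$ enclose a slice before they merge. This is the slice decomposition of
\cite{BG}, performed in the two cells of a tessellation with delays as in
\cite{Mie}.
\item[(S2)] Cutting a ring with $t$ steps along the descending path from its
inner apex to its outer apex gives a strip with $t$ steps. The ring is determined
by this strip and its inner shape.
\end{itemize}

\section{Triangulations of small diameter}\label{sec:conf}

In this section $g=g_c$, and $R=2^jr^2$ with $j\ge0$ bounded by an absolute
constant. A slice is \emph{$R$-bounded} if it has at most $R2^r$ faces, its edges
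have length at most $RL$, and its heights differ by at most $RL$. Let $T=T_R$ be
the matrix of the elementary strips whose slice, if any, is $R$-bounded, and whose
gates have heights in $[0,RL]$ and lengths at most $RL$. It is symmetric,
nonnegative, and of size at most $e^P$.

\begin{prop}\label{prop:gap}
We have $\|T\|_2\le e^{-2\delta}$ with $\delta=1/P$.
\end{prop}

\begin{proof}
Let $\tau\le2^r$ and consider $\tau^{-1}\sum_{\tau\le t<2\tau}T^t$. Each vertex of
a strip descends to the end of the first or of the second arm; we say that it has
type $1$ or $2$. Sort the strips according to the numbers of edges of their two
tails, the interval $[2^j,2^{j+1})$ containing their number of faces, and a type
$i$ such that at least half of their faces have a vertex of type $i$. There are
at most $P$ classes.

The matrix of a class is block diagonal, with one block for each pair of tails.
After erasing the tails, a block is entrywise at most the matrix $B$ of the
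strips with empty tails, with the same $i$ and $j$, and with prescribed heights at
the ends of the two arms. The factor $\tau^{-1}$ is included in $B$.

We have $\|B\|_2^6\le\operatorname{Tr}(BB^T)^3$. By (S1), a term of the trace is
a triangulation with two sources and six marked interface edges. It has $n$ faces
with $\tau\le n\le\min(12\cdot2^j,L)$, and its metric diameter is at most $7RL$.
The marks can be chosen in at most $(12\tau)^6$ ways, which is compensated by the
factor $\tau^{-6}$.

Let $u$ be the source of type $i$. The first, third and fifth strips share no
edge, since the strips between them have empty tails. Hence $u$ is a star for any
three vertices of type $i$ taken in these three strips. Each of the three has at
least $n/24$ corners of type $i$. So $u$ is a star for a proportion at least
$72^{-3}$ of all triples of corners. We bound the number of such $u$ by averaging
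Lemma~\ref{lem:random}(b) over the triples. The other source can be chosen in at
most $Cn$ ways. By \eqref{eq:two},
\[ \|B\|_2^6\le C\psum_{\substack{n\ge\tau\\ \text{graph diameter}\le7R}}
g^n\omega(M)\,n\cdot R^2n^{2/3}\le CR^3\tau^{-1/3}. \]
Thus $\tau^{-1}\sum_{\tau\le t<2\tau}T^t$ has norm at most $P\tau^{-1/18}$, which
is at most $1/2$ when $\tau$ is a suitable power of $r$. Since $\|T\|_2$ is an
eigenvalue of $T$, we get $\|T\|_2^{2\tau}\le1/2$.
\end{proof}

By (S2), the rings with $t$ steps in $R$-bounded slices satisfy
\begin{equation}\label{eq:long}
\sum_{w,w'}H(w,w')\le e^{P-2\delta t}.
\end{equation}

Consider now the decorated triangulations with at most $2R2^r$ faces whose
lengths and metric diameter are at most $2RL$. We claim that, for some
$\Lambda\le P$, those violating condition (iii) of regularity have total weight at
most $1/L$. By (S1), long interfaces contribute at most
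$C\sum_{t>\Lambda}\operatorname{Tr}T_{2R}^t$. If a dual tree has a path longer than
$\Lambda$, the corresponding opening is $4R$-bounded, and consists of a ring with
at least $\Lambda/2$ steps filled with a slice having one face. Both
contributions are at most $e^{P-\Lambda/P}$, which proves the claim.

Let $\alpha_R(N)$ be the norm of the vector of the $R$-bounded slices with a
number of faces in $[N,2N)$.

\begin{prop}\label{prop:leaves}
For all $N\ge1$ we have $\alpha_R(N)\le PN^{-19}$.
\end{prop}

\begin{proof}
We may assume $N\le R2^r$. We apply \eqref{eq:double}, noting that there are at
most $P$ shapes. The triangulations which occur have $n\in[2N,4N)$ faces, and
are of the kind just considered. Each has at most $CN^2$ pairs $(\rho,e)$. By the
claim above, Lemma~\ref{lem:random}(a,c) and \eqref{eq:two}, those which are not
$\Lambda$-regular contribute at most
$P(N^2/L+Ne^{-\sqrt N})\le PN^{-100}$.

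In a regular one, each cycle to be counted separates at least $4/9$ of all pairs
of faces. By Lemma~\ref{lem:mirrors} there are at most $P\sqrt N$ pairs
$(\rho,e)$. Writing $\Sigma$ for the sum $\sum'\wt(M)$ over the regular
triangulations which occur, we obtain
\begin{equation}\label{eq:alpha}
\alpha_R(N)^2\le P\sqrt N\,\Sigma+PN^{-100}.
\end{equation}
By \eqref{eq:two} we have $\Sigma\le PN^{-2}$, whence
$\alpha_R(N)\le PN^{-3/4}$.

To improve this, we cut a regular triangulation into three large slices. We may
assume $\Lambda\ge2$ and $N\ge4\Lambda$, since any power of $N$ is otherwise at
most $P$. Put $s=N/(4\Lambda)$ and take the dual tree of any source. Some face
$abc$ has three branches with more than $s$ faces each. Otherwise the tree would
consist of a path with at most $\Lambda$ edges carrying branches of size at most
$s$, and we would have $n\le(\Lambda+1)(3s+1)<2N$.

Move the source to the first common vertex of the descending paths from $a,b,c$.
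The lengths being generic, these paths remain descending, and the cycles of
$ab,bc,ca$ do not change. The new source lies on one of these cycles, say that of
$ab$. Both regions bounded by this cycle are then slices, and the one containing
the face $abc$ has two children. If $A$ is the vector of the $2R$-bounded slices
with at least $s$ faces, Lemma~\ref{lem:bilinear} gives
\[ \Sigma\le\sum_wA(w)\,Q(A,A)(w)\le C\|A\|^3
\le C\Bigl(\sum_{j\ge0}\alpha_{2R}(2^js)\Bigr)^3. \]
Together with \eqref{eq:alpha}, this shows that a bound
$\alpha_{2R}(N)\le PN^{-\theta}$ for all $N$, with $3/4\le\theta\le19$, implies
$\alpha_R(N)\le PN^{-\theta'}$ with
$\theta'-\frac12=\frac32(\theta-\frac12)$. Starting from $\theta=3/4$, we exceed
$19$ after eleven iterations.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conf}]
We apply Lemma~\ref{lem:criterion} to the $R$-bounded slices, with $R=2r^2$ and
$h=1/(\Lambda\ell)$. Here $\Lambda\ge1/\delta$ is a large enough power of $r$,
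which does not depend on $\ell$.

A ring with $t$ steps whose lateral slices have fewer than $\ell$ faces has at
most $t\ell$ faces. Its extra weight is thus at most $e^{t/\Lambda}$. By
\eqref{eq:long}, the rings with $t>\Lambda$ contribute at most
$\sum_{t>\Lambda}e^{P-\delta t}\le1$ to $\|H\|$. By Lemma~\ref{lem:ring} with
$p=2R+1$, summed over $V\le\Lambda\ell$, the others contribute at most
$P\ell^9$. Proposition~\ref{prop:leaves} now gives $\gamma^2\alpha\le P/\ell$. The
lemma therefore applies when $\ell$ is a suitable power of $r$, and then $h=1/P$.

Take a spin triangulation with $n\le2^r$ faces and graph diameter at most $r$.
With probability at least $1-Cn^2/L-\frac32ne^{1-r}\ge1/2$, its lengths are
generic and at most $rL$. Its openings are then $R$-bounded. Hence
$Z_n(r)g_c^n\le2e^{P-n/P}$ for $n\ge\ell$. For $n<\ell$ the theorem follows from
Proposition~\ref{prop:basic}(a).
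\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:diam}]
Take $c=1/(5K)$ and $r=\lfloor n^c\rfloor$. By Theorem~\ref{thm:conf} and
Proposition~\ref{prop:basic}(c),
\[ Z_n(r)/Z_n\le\exp\bigl(n^{1/5}-n^{4/5}+Cn^{2/3}\log n\bigr).\qedhere \]
\end{proof}

\section{Application to the two-point function}\label{sec:mass}

We now prove Theorem~\ref{thm:mass}. It suffices to show that, for large $r$,
\begin{equation}\label{eq:goal}
m(g)\ge1/r\quad\Longrightarrow\quad\log(g_c/g)\ge1/P .
\end{equation}
Assume $m(g)\ge1/r$. We first show that $Z_ng^n$ decays as a stretched
exponential, then use Lemma~\ref{lem:criterion} to make this decay exponential.

Let $n$ be larger than a suitable power of $r$, and $D=\lfloor n^{1/(3K)}\rfloor$.
Theorem~\ref{thm:conf} and Proposition~\ref{prop:basic}(b) give
\[ Z_ng^n\le Z_n(D)g_c^n+\sum_{d>D}G_d(g)
\le e^{n^{1/3}-n^{2/3}}+Cre^{-D/r}. \]
Hence there is an absolute $\varepsilon>0$ such that
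\begin{equation}\label{eq:stretch}
\zeta(N)\le\exp(-N^\varepsilon)\qquad\text{for }N\ge P.
\end{equation}

We work with the class of all slices whose edges have length at most $2rL$, with
no constraint on heights or sizes. A slice with fewer than $2\ell$ faces has at
most $C\ell^2$ possible shapes. So \eqref{eq:double} gives
\begin{equation}\label{eq:alphamass}
\alpha\le C\ell^3\zeta(2\ell)^{1/2}.
\end{equation}

Call a ring a \emph{lune} if its two apexes coincide. By (S2), a lune is a strip
in which the ends of the two arms are identified, and both make the same
contribution to their matrices. Consider the lunes with $V\ge1$ faces. Given the
inner shape, there are at most $CV^4$ choices for the outer shape and the numbers
of edges of the tails. For each choice the kernel is block diagonal, as in the
proof of Proposition~\ref{prop:gap}. After erasing the tails, (S1) shows that a
block $B$ satisfies $\|B\|_2^2\le\operatorname{Tr}BB^T\le CV^4\zeta(2V)$, the
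factor $V^4$ accounting for two sources and two marked edges. Thus the kernel of
these lunes satisfies
\begin{equation}\label{eq:lune}
\|H\|\le CV^6\zeta(2V)^{1/2}.
\end{equation}

Next take a ring which is not a lune, and whose lateral slices have fewer than
$\ell$ faces. Go outwards from its inner boundary, and cut just before the first
step at which the apex changes. The inner part is a lune. As the apex changes at
the next step, one side of the cycle along which we cut either has no edge or lies
on the boundary of a lateral slice. It has therefore at most $3\ell$ edges. The
other side is a geodesic, so it has at most $2r(3\ell+1)$ edges. The outer part is
thus a ring to which Lemma~\ref{lem:ring} applies with $p=12r\ell$.

Let $H_V$ be the kernel of all rings with $V$ faces whose lateral slices have
fewer than $\ell$ faces. There are absolute integers $K_1,K_2\ge1$ such that
\begin{equation}\label{eq:HV}
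\|H_V\|\le\bigl(r\ell(V+1)\bigr)^{K_1}\ \text{ for all }V,\qquad
\|H_V\|\le V^{-2}\ \text{ for }V\ge V_0:=(r\ell)^{K_2}.
\end{equation}
The first bound follows from \eqref{eq:lune} and the last assertion of
Lemma~\ref{lem:ring}. For the second, one of the two parts has at least $V/2$
faces. We bound this part by \eqref{eq:lune}, or by Lemma~\ref{lem:ring} with
$k=1$. This gains a factor $\zeta(V)^{1/2}\le\exp(-V^\varepsilon/2)$, at the cost
of $e^{\ell P}$ and of a fixed power of $r\ell V$.

Take $h=1/V_0$. Each step adds at most $\ell$ faces to a ring. So any of our rings
can be cut into rings with between $V_0$ and $2V_0$ faces, followed by one with
fewer than $V_0$ faces. Since $e^2\sum_{V\ge V_0}V^{-2}\le1/2$, summing a geometric
series shows that we may take $\gamma=(r\ell)^{K_3}$, with $K_3$ absolute. By
\eqref{eq:stretch} and \eqref{eq:alphamass}, the condition
$\gamma^2\alpha\le1/C$ holds when $\ell$ is a suitable power of $r$. Then $h=1/P$.

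Finally, let $n=2^r$. As before, the lengths are generic and at most $rL$ with
probability at least $1/2$, so Lemma~\ref{lem:criterion} gives
$Z_ng^n\le2e^{P-n/P}$. Comparing with Proposition~\ref{prop:basic}(c),
\[ n\log(g_c/g)\ge n/P-P-Cn^{2/3}\log n . \]
This proves \eqref{eq:goal}, and Theorem~\ref{thm:mass} follows.

\end{document}
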